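\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{exa}[teo]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\up}[1]{\lceil #1\rceil}
\newcommand{\down}[1]{\lfloor #1\rfloor}

\begin{document}
\title{The optimal volume bound for the fifth canonical map of a threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the $r$-th canonical map of a threefold of general type with volume greater than $4/3$ is birational for every $r\ge5$. The constant $4/3$ is optimal. We also show that the second plurigenus is positive when the volume exceeds $36$.
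\end{abstract}

\section{Introduction.}

Let $X$ be a complex projective variety of general type, with plurigenera $P_r$ and pluricanonical maps $\phi_r$. For surfaces, Bombieri \cite{bom} proved that $\phi_r$ is birational when $r\ge5$. Hacon--M$^{\rm c}$Kernan \cite{hm}, Takayama \cite{tak} and Tsuji \cite{tsu} proved that a uniform bound of this kind exists in every dimension. In dimension three the bound is much larger than $5$, but Todorov \cite{tod} found that this is caused only by threefolds of small volume. He proved that $P_2>0$ if $\vol(X)>2304^3$, and that $\phi_5$ is birational if $\vol(X)>4355^3$.

These constants have since been lowered. Di Biagio \cite{dib} obtained $879^3$ and $2\cdot1917^3$ respectively. For birationality, M.~Chen \cite{chen} obtained $12^3$, and recently Chen and Ding \cite{cd} showed that $\vol(X)\ge86$ is enough. They ask for the optimal constant (\cite{cd}, Question 1.1). We improve both of Todorov's theorems, and our main result, Theorem \ref{bir}, answers this question in dimension three.

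\begin{teo}\label{ptwo}
A projective threefold of general type with $\vol(X)>36$ has $P_2>0$.
\end{teo}

\begin{teo}\label{bir}
If $X$ is a projective threefold of general type with
$$\vol(X)>\frac43,$$
then $\phi_r$ is birational for every $r\ge5$.
\end{teo}

Neither number in Theorem \ref{bir} can be improved. The general hypersurface of degree $22$ in $\mathbb P(1,1,3,4,11)$ has volume $4/3$, and its fifth canonical map is not birational (Example \ref{ex}). The product of a surface with $K^2=1$, $p_g=2$ and a curve of large genus has large volume and non-birational $\phi_4$. We do not claim that the constant in Theorem \ref{ptwo} is optimal.

Here is an outline of the proofs. Theorem \ref{ptwo} follows Todorov's division into cases according to the dimension of a log canonical centre. A two-dimensional centre gives a pencil, and we combine estimates for restricted volumes with the use of Reid's formula and of $2$-forms, as in \cite{cd}.

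For Theorem \ref{bir} we choose the centre more carefully: we minimize the log canonical threshold at a general point over the basis type divisors of Fujita--Odaka \cite{fo} and Blum--Jonsson \cite{bj}. One basis can be adapted to two filtrations at once, a device taken from \cite{az} and \cite{zhu}. This lets us treat two points at the cost of one, and it forces the minimal centres to be the fibres of a rational map. To our understanding, a minimization over valuations is also the starting point of the recent work \cite{oai} on Fujita's conjecture; we use no result from it.

The constant $4/3$ appears when the centres are surfaces. It comes from two integrality arguments. One shows that $K_X^2\cdot F>2/3$ for the general member $F$ of a pencil. The other is a form of the rounding argument on curves used by J.~A.~Chen and M.~Chen \cite{cc}. We link them by concavity and by Sakai's approach to Reider's theorem through Zariski decompositions \cite{sak2}.

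\section{Preliminaries.}

\subsection{Notation.}

The ground field is $\mathbb C$. Both theorems are birational statements, so from now on $X$ is the canonical model of the threefold. We put $K=K_X$ and $V=K^3=\vol(X)$. The symbol $\sim$ denotes $\Q$-linear equivalence, and $A(E)$ is the log discrepancy of a prime divisor $E$ over $X$. A linear system \emph{separates} two points if some member contains exactly one of them.

A curve through a very general point of a variety of general type has geometric genus at least two. If $C\subset X$ is a curve that meets the smooth locus, then
\begin{equation}\label{floor}
\deg(\text{moving part of }|nK|\text{ on the normalization of }C)\le\down{nK\cdot C}.
\end{equation}

For a big $\Q$-divisor $D$ on a smooth surface, $P(D)$ is the positive part of its Zariski decomposition. It is the largest nef $\Q$-divisor below $D$, so it is monotone and superadditive in $D$. The volume is $C^1$ on the big cone, its square root is concave, and by \cite{bfj}
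\begin{equation}\label{der}
\frac{d}{du}\vol(D-uC)=-2\,P(D-uC)\cdot C .
\end{equation}
A surface has countably many curves of negative self-intersection. Hence negative parts avoid very general points, and an irreducible curve through a very general point is nef.

\subsection{Volumes.}\label{vols}

Let $\pi:W\to X$ be a resolution that dominates a terminal minimal model. Let $f:W\to B$ be a morphism onto a curve with connected fibres, and let $F$ be a very general fibre. Write $K_W=\pi^*K+R$ and
$$H=(K_W-R)|_F=\pi^*K|_F.$$

Fix another fibre $F_*$. Let $m>0$ and $t\ge0$ be rational numbers with $mK_W-tF_*$ big. For $k$ large and divisible, take a log resolution $\mu:W'\to W$ of $|k(mK_W-tF_*)|$, with fixed part $k\Phi$. On $F'=\mu^{-1}(F)$ we obtain the nef and big $\Q$-divisor
$$M=(m\mu^*K_W-\Phi)|_{F'}.$$
We call it an \emph{approximation of type} $(m,t)$. Approximations live on a countable directed family of smooth models of $F$, and we identify them with their pull-backs. The divisor $mH$ is an approximation of type $(m,0)$. By multiplying sections, a positive rational combination of approximations is bounded above by an approximation whose type is the same combination of the types.

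Fix $m$, and let $\tau$ be the supremum of those $t$ for which $mK_W-tF$ is big. For $0\le t<\tau$ the very general fibre $F$ is not in the augmented base locus of this class. Let $g(t)$ be the square root of its restricted volume on $F$. For rational $t$, the number $g(t)^2$ is the supremum of $M^2$ over approximations of type $(m,t)$ (\cite{elmnp}, Theorem 2.13). The function $g$ is continuous, concave by the Hodge index theorem, and non-increasing because $F$ moves. We have $g(0)^2=m^2H^2$, and by \cite{bfj}
\begin{equation}\label{int}
\vol(mK_W-tF)=3\int_t^\tau g(s)^2\,ds .
\end{equation}

\begin{lem}\label{line}
Suppose that $0\le t_0<a<\tau$ and $g(a)\le b<g(t_0)$. Then there is a number $\theta$ with
$$\tau\le\theta\le a+\frac{b(a-t_0)}{g(t_0)-b}$$
such that, for $0\le t<\tau$,
$$g(t)\le b\,\frac{\theta-t}{\theta-a},\qquad \vol(mK_W-tF)\le b^2\,\frac{(\theta-t)^3}{(\theta-a)^2}.$$
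\end{lem}
\begin{proof}
Raise a supporting line of $g$ at $a$ until it passes through $(a,b)$. Let $\theta$ be its zero, and apply \eqref{int}.
\end{proof}

\begin{lem}\label{hodge}
Every component of the fractional part of $H$ has $H$-degree zero, and
$$V\,(H\cdot K_F-H^2)\le (H^2)^2 .$$
\end{lem}
\begin{proof}
The terminal minimal model $X_0$ has isolated singularities. So a component of $R$ with non-integral coefficient maps to a point, which gives the first assertion.

Let $T\in|kK_{X_0}|$ be general, with $k$ large and divisible. Both $T$ and its inverse image $T'\subset W$ are smooth. Thus $T'\to T$ is a sequence of blow-ups, and $R|_{T'}=\sum E_i$, where the $E_i$ are the total transforms of the exceptional curves. Write $F|_{T'}=G-\sum m_iE_i$, with $G$ pulled back from $T$ and $m_i\in\mathbb Z$. Since $(F|_{T'})^2=0$,
$$G^2=\sum m_i^2\ge\sum m_i=R\cdot F\cdot T'=k\,(H\cdot K_F-H^2).$$
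The Hodge index theorem on $T$ gives $kV\cdot G^2\le(kH^2)^2$.
\end{proof}

\subsection{Vanishing theorems.}

The first lemma is the usual consequence of Nadel vanishing (\cite{laz}, Section 9.4), applied on a resolution.

\begin{lem}\label{nadel}
Let $\Delta\sim cK$ be effective and let $m>c$ be an integer. Smooth points of $X$ that are isolated in the non-klt locus of $(X,\Delta)$ impose independent conditions on $|(m+1)K|$.
\end{lem}

\begin{lem}\label{lift}
In the setting of Section \ref{vols}, let $m$ be a positive integer.
\begin{enumerate}
\item If $M$ has type $(m,1)$, then every section of $K_{F'}+\up M$ extends to an $(m+1)$-canonical form.
\item If $M$ has type $(m,2)$ and $H^0(K_{F'}+\up M)\ne0$, then $|(m+1)K|$ separates any two points of a dense open set that lie on different fibres.
\end{enumerate}
\end{lem}
\begin{proof}
The divisor $K_{W'}+m\mu^*K_W-\down\Phi$ is at most $(m+1)K_{W'}$, and it restricts to $K_{F'}+\up M$. By Kawamata--Viehweg vanishing, its sections surject onto those on one general fibre in (1), and onto those on the union of any two general fibres in (2).
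\end{proof}

The lemma also applies on higher models of $F'$, since adjoint sections there push forward to $F'$.

On a smooth surface $Y$ we have $H^i(K_Y+\up P)=0$ for $i>0$ and every nef and big $\Q$-divisor $P$, with no normal crossing hypothesis \cite{sak1}. This gives the following lemma.

\begin{lem}\label{curve}
Let $M$ be a $\Q$-divisor on $Y$ and let $C$ be a reduced curve with nef components $C_i$. Suppose that $M-C$ is big, with Zariski decomposition $P+N$. Then
$$H^0(Y,K_Y+\up{M-N})\longrightarrow H^0(C,\omega_C\otimes\OO(\up P))$$
is surjective, and $\up P\cdot C_i\ge P\cdot C_i>0$.
\end{lem}

If $C$ is integral of arithmetic genus at least two, then the sheaf on the right has a non-zero section. It is very ample when $P\cdot C>2$.

We will also use a consequence of Mukai's duality \cite{muk}. If $\mathcal F\neq0$ is a coherent sheaf on an abelian variety, and $H^i(\mathcal F\otimes\alpha)=0$ for all $i>0$ and all $\alpha\in\mathrm{Pic}^0$, then $H^0(\mathcal F)\ne0$.

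\begin{lem}\label{nonv}
Let $M$ be a nef and big $\Q$-divisor on a smooth surface $Y$ of general type. If $M^2>4$ or $q(Y)>0$, then $H^0(K_Y+\up M)\ne0$.
\end{lem}
\begin{proof}
If $M^2>4$, take an effective $D\sim(1-\epsilon)M$ of multiplicity greater than $2$ at a very general point $x$. If a curve $C$ through $x$ has coefficient at least one in $D$, apply Lemma \ref{curve}. Otherwise $x$ is isolated in the non-klt locus of $D+\up M-M$, and Nadel vanishing gives a section.

If $q(Y)>0$, let $\mathcal F$ be the direct image of $\OO(K_Y+\up M)$ under the Albanese map. A general fibre of this map over its image is finite, or consists of curves of genus at least two on which $\up M$ has positive degree. So $\mathcal F\ne0$. By vanishing on $Y$, the higher direct images are zero and $\mathcal F$ satisfies Mukai's condition.
\end{proof}

\section{Proof of Theorem \ref{ptwo}.}

Suppose that $V>36$ and $P_2=0$. Then $p_g(X)=0$. Also $q(X)=0$, since irregular threefolds of general type have $P_2>0$ (\cite{ch}, see also \cite{cc}). Reid's formula \cite{reid} gives $P_2\ge V/2-3\chi(\OO_X)$. Hence $\chi(\OO_X)\ge7$, and every resolution of $X$ has
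\begin{equation}\label{forms}
h^{2,0}\ge6 .
\end{equation}

Choose a rational $c<1$ with $c^3V>35$, and a very general point $x$. For $k$ large and divisible, let $\Lambda_k\subset|kcK|$ consist of the members with multiplicity at least $3k$ at $x$. Its dimension is at least $(c^3V-27)k^3/6+o(k^3)$.

\medskip
\emph{Case I - for some $k$, no fixed component of $\Lambda_k$ through $x$ has multiplicity $k$ or more.}

A general member of $\Lambda_k$, divided by $k$, is not klt at $x$, and its components through $x$ have coefficients less than one. Rescale it and apply tie-breaking (\cite{hm}, Lemma 2.5). We obtain an effective $\Delta\sim c'K$, with $c'<1$, which near $x$ is lc with a unique lc place $E$. The centre $Z\ni x$ of $E$ has dimension at most one.

Let $\rho:Y\to X$ be a log resolution containing $E$, and put $M=\rho^*(K-\Delta)$. Then $K_Y+E+\up M\le2K_Y$, and by vanishing
$$H^0(K_Y+E+\up M)\longrightarrow H^0(K_E+\up M|_E)$$
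is surjective. Over a neighbourhood of $x$, the divisor $K_Y+E+\up M$ is linearly equivalent to $K_{Y/X}+E-\down{\rho^*\Delta}$. The latter is effective and does not contain $E$. If $Z=\{x\}$, this gives $P_2>0$.

If $Z$ is a curve, it shows that the direct image $\mathcal F$ of $\OO(K_E+\up M|_E)$ on the normalization $\widetilde Z$ is non-zero. Numerically, $\up M|_E$ is the pull-back of an ample $\Q$-divisor on $\widetilde Z$ plus a klt boundary. Koll\'ar's vanishing theorem (\cite{kol}, Corollary 10.15) gives $H^1(\mathcal F\otimes\alpha)=0$ for all $\alpha\in\mathrm{Pic}^0(\widetilde Z)$. Since $\widetilde Z$ embeds in its Jacobian, $H^0(\mathcal F)\neq0$. Again $P_2>0$, a contradiction.

\medskip
\emph{Case II - every $\Lambda_k$ has such a fixed component.}

The fixed components of $\Lambda_{jk}$ are among those of $\Lambda_k$, so one surface $\Sigma\ni x$ occurs for infinitely many $k$. On a fixed resolution $W_0$ we get
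$$\vol(K_{W_0}-\Sigma)\ge c^3V-27>8.$$
As $\mathrm{Pic}(W_0)$ is countable and $x$ is very general, $\dim|\Sigma|\ge1$. Resolving a pencil in $|\Sigma|$ and taking the Stein factorization, we obtain $f:W\to B$ as in Section \ref{vols}, with $\vol(K_W-F)>8$.

Take $m=1$, so that $\tau>1$. Since $P_2=0$, Lemmas \ref{lift} and \ref{nonv} show that $q(F)=0$ and $g(1)\le2$. A $2$-form on $W$ that restricts to zero on $F$ restricts to zero on all smooth fibres. It is then generically a section of $f^*\Omega_B\otimes\Omega_{W/B}$, so it vanishes because $q(F)=0$. By \eqref{forms} we get $p_g(F)\ge6$, and by Noether's inequality the minimal model of $F$ has $K^2\ge8$.

The Hodge index theorem now gives $H\cdot K_F\ge\sqrt8\,g(0)$, and Lemma \ref{hodge} gives
$$V\bigl(\sqrt8-g(0)\bigr)\le g(0)^3 .$$
Since $V>36$, this forces $g(0)>12/5$. Apply Lemma \ref{line} with $(t_0,a,b)=(0,1,2)$. We find $\theta<6$ and $8<\vol(K_W-F)\le4(\theta-1)$, so $3<\theta<6$. Therefore
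$$V\le\frac{4\theta^3}{(\theta-1)^2}<\frac{4\cdot6^3}{5^2}<36,$$
a contradiction. \qed

\section{Proof of Theorem \ref{bir}.}

Assume that $V>4/3$ and fix an integer $m\ge4$. We show that $|(m+1)K|$ is birational.

Let $kK$ be Cartier and put $N_k=h^0(kK)$. A \emph{basis type divisor} is a divisor
$$D=\frac1{kN_k}\sum_{i=1}^{N_k}\mathrm{div}(s_i)\sim K,$$
where $(s_i)$ is a basis of $H^0(kK)$. A basis is \emph{adapted} to a filtration if each step of the filtration is spanned by part of the basis. Any two filtrations have a common adapted basis (\cite{az}, Lemma 3.1).

For a valuation $v$, let $S_k(v)$ be the maximum of $v(D)$ over basis type divisors. It is attained by the bases adapted to $v$. For a prime divisor $E$ on a resolution $\pi:W\to X$, put
$$S(E)=\frac1V\int_0^\infty\vol(\pi^*K-tE)\,dt.$$
Given $\epsilon>0$, for all large $k$ the inequality $S_k(E)\le(1+\epsilon)S(E)$ holds for all $E$ simultaneously (\cite{bj}, Corollary 2.10).

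Let $w$ be a monomial valuation with positive integral weights $(1,1,e)$ at a smooth point. The condition $w(s)\ge b$ has codimension at most $b^3/6e+O(b^2)$. Since $N_k=Vk^3/6+O(k^2)$, we get
$$S_k(w)\ge\tfrac34(eV)^{1/3}-o(1),$$
where the error is independent of the point and of the coordinates. Now $V^{1/3}>11/10$ and $\frac34(2V)^{1/3}>1+\eta$, where $\eta=1/100$. So we may fix $\epsilon$, and then $k$, such that the bound from \cite{bj} holds and, at every smooth point $x$,
\begin{equation}\label{choice}
\tfrac13S_k(\ord_x)>\tfrac{11}{40}(1+\epsilon),\qquad S_k(w)>1+\eta\quad\text{for weights }(1,1,2).
\end{equation}

The log canonical threshold of $D$ at $x$ is a constructible function of the basis and of $x$. Its minimum over all bases is therefore a constant $\lambda\in\Q$ on a dense smooth open set $U\subset X$. By \eqref{choice},
\begin{equation}\label{lam}
(1+\epsilon)\lambda<\frac{40}{11}<4 .
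\end{equation}

Call a prime divisor $E$ over $X$, and also its centre, \emph{extremal} if the centre meets $U$ and $A(E)=\lambda S_k(E)$. Every pair $(U,\lambda D)$ is lc, and its lc places are extremal. Conversely, any two extremal divisors are lc places of a single such pair, given by a basis adapted to both. The components of an intersection of lc centres are lc centres (\cite{kaw}, Proposition 1.5). Hence the components of an intersection of two extremal centres in $U$ are extremal.

The extremal centres cover $U$. They form finitely many algebraic families, as one sees by taking log resolutions over a stratification of the space of bases. Let $d\le2$ be the least dimension for which they are Zariski dense. Shrink $U$ so that it meets no extremal centre of smaller dimension. Then distinct $d$-dimensional extremal centres are disjoint in $U$, and one family of them dominates $X$. After shrinking $U$ again, they are the closures of the fibres of a smooth morphism on $U$. We treat the three values of $d$ in turn.

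\medskip
\emph{Case I - $d=0$.}

Given distinct $x,y\in U$, choose $D$ such that both points are lc centres of $(U,\lambda D)$. Let $G$ be a general member through $x$ and $y$ of a large multiple of $K$. For $0<\delta'\ll\delta\ll1$, the non-klt locus of $(1-\delta')\lambda D+\delta G$ in $U$ is $\{x,y\}$. We conclude by \eqref{lam} and Lemma \ref{nadel}.

\medskip
\emph{Case II - $d=1$.}

We may assume that all extremal curves $C$ have the same degree $\xi=K\cdot C$ and the same geometric genus $\gamma\ge2$. Put
$$a=2-\tfrac12(1+\eta)\lambda>0 .$$

\begin{claim}\label{flag}
Let $p\in U$ and let $C$ be the extremal curve through $p$. There is a complete flag $\mathcal F_p$ in $H^0(kK)$ with the following property. Let $D$ come from a basis adapted to $\mathcal F_p$, and let $G$ be an effective $\Q$-divisor not containing $C$.
\begin{enumerate}
\item If $(G\cdot C)_p\ge a$, then $(U,\lambda D+G)$ is not lc at $p$.
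\item If $p'\in C\cap U$ and $(G\cdot C)_{p'}>1$, then $(U,\lambda D+G)$ is not lc at $p'$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $E$ be an extremal divisor with centre $C$. Choose local coordinates at $p$ with $T=\{z_3=0\}$ transverse to $C$, and let $w$ have weights $(1,1,2)$. Take a basis $(s_i)$ adapted to $\ord_E$ and $w$. Order it so that the pairs $(\ord_Es_i,w(s_i))$ are lexicographically non-decreasing. Let $\mathcal F_p$ consist of the subspaces $\langle s_i,\dots,s_{N_k}\rangle$.

A basis adapted to $\mathcal F_p$ has the form $\sum_{j\ge i}c_{ij}s_j$ with $c_{ii}\ne0$. Let $D$ be its divisor. Keeping only the terms with $\ord_Es_j=\ord_Es_i$ gives a second basis, with divisor $D'$. Both bases are adapted to $\ord_E$, and they have the same leading terms along $E$. By the ordering, $w(D')\ge S_k(w)$. Thus
$$w(\lambda D'+aT)>(1+\eta)\lambda+2a=4.$$
The log discrepancy of $w$ is $4$, so $\lambda D'+aT$ is not lc at $p$.

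By \cite{bchm}, Corollary 1.4.3, there is a projective birational morphism $\rho:Y\to U$, with $Y$ $\Q$-factorial, whose only exceptional divisor is $E$. As $U$ is smooth, $E$ is the whole exceptional locus, and it contains $\rho^{-1}(p)$. Denoting strict transforms by a subscript, we have
$$K_Y+E+\lambda D_Y=\rho^*(K+\lambda D),$$
and likewise for $D'$. The divisor $kN_k(D_Y-D'_Y)$ is the divisor of a rational function that restricts to $1$ on $E$. So $\lambda D_Y$ and $\lambda D'_Y$ have the same different $\Theta\ge0$ on the normalization $E^\nu$.

Let $\psi:E^\nu\to C\cap U$ be the induced surjection. By inversion of adjunction for log canonicity \cite{kwk}, the pair $(E^\nu,\Theta+a\psi^*p)$ is not lc over any neighbourhood of $p$. In (1) we have $\psi^*(G|_C)\ge a\psi^*p$. In (2) the divisor $\psi^*(G|_C)$ has a coefficient greater than one over $p'$. Both assertions now follow by adjunction.
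\end{proof}

Such divisors $G$ are easy to construct. Let $b>0$ and $c>b/\xi$ be rational. For $l$ large and divisible, $\OO_C(lcK-lb\,p)$ is globally generated. By Serre's theorems, so is $\OO_X(lcK)\otimes(\mathcal I_C+\mathfrak m_p^{lb})$. A general section, divided by $l$, gives $G\sim cK$ with $(G\cdot C)_p\ge b$. It comes from a linear system whose only base point is $p$.

Suppose that we choose such general divisors $G_i$ at distinct points $p_i\in U$, and that $\lambda D+G_i$ is not lc at $p_i$. By Bertini's theorem, for small $\delta>0$ the non-klt locus in $U$ of
\begin{equation}\label{cut}
(1-\delta)\lambda D+\sum G_i
\end{equation}
consists exactly of the points $p_i$.

\begin{claim}
We have $\xi\ge1$.
\end{claim}
\begin{proof}
Suppose that $\xi<1$. Choose a large integer $n$ with $n\xi\in\mathbb Z$, and put $j=n\xi-2$. Let $p_1,\dots,p_j$ be any distinct points of $C\cap U$, and take a basis adapted to $\mathcal F_{p_1}$ and $\mathcal F_{p_2}$. Use $b=a$ at $p_1,p_2$, and $b$ slightly larger than $1$ at the other points. We have
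$$\lambda+\frac{2a+j-2}{\xi}=n+\lambda-\frac{(1+\eta)\lambda}{\xi}<n .$$
So Claim \ref{flag}, \eqref{cut} and Lemma \ref{nadel} show that the $p_i$ impose independent conditions on $|(n+1)K|$.

Let $\mathcal L$ be the moving part of this system on the normalization $\widetilde C$. By \eqref{floor}, $j-1\le\deg\mathcal L\le n\xi=j+2$. Since $j$ is large, a general $Z\in|\mathcal L-K_{\widetilde C}|$ is reduced and lies in $U$. Its degree is at most $j$. But $h^0(\mathcal L(-Z))=\gamma$, whereas $h^0(\mathcal L)-\deg Z=\gamma-1$. So $Z$ does not impose independent conditions, a contradiction.
\end{proof}

Now let $x,y\in U$ be distinct points, on the same extremal curve or not. Take a basis adapted to $\mathcal F_x$ and $\mathcal F_y$, and use $b=a$ at both points. Since
$$\lambda+2a/\xi\le\lambda+2a=4-\eta\lambda<m,$$
the same argument shows that $|(m+1)K|$ separates $x$ and $y$.

\medskip
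\emph{Case III - $d=2$.}

The extremal surfaces give a fibration $f:W\to B$, and we use the notation of Section \ref{vols}. We have $\lambda S_k(F)=1$, so $S(F)>11/40$ by \eqref{lam}. By \eqref{int}, $mS(F)$ is the mean of $t$ for the measure $g(t)^2dt$. Therefore
\begin{equation}\label{mean}
m^3V=3\int_0^\tau g^2\,dt>\frac{256}3,\qquad 3\int_0^\tau(t-1)g^2\,dt>\frac{m^3V}{10}.
\end{equation}
As $g$ is non-increasing, the second inequality implies $\tau>2$.

\begin{claim}\label{twothirds}
We have $H^2>2/3$.
\end{claim}
\begin{proof}
Suppose that $H^2\le2/3$. It suffices to prove
\begin{equation}\label{goal}
H\cdot K_F\ge\tfrac32H^2,
\end{equation}
because Lemma \ref{hodge} then gives $V\le2H^2\le4/3$.

Let $\sigma:F\to F_0$ be the map to the minimal model, and write $K_0=K_{F_0}$ and $H_0=\sigma_*H$. Call an irreducible curve on $F_0$ \emph{null} if its strict transform has $H$-degree zero. There are finitely many null curves. By Lemma \ref{hodge} they support the fractional part of $H_0$.

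Call $Q=K_0+Z$ \emph{admissible} if $Z$ is an effective $\Q$-divisor, supported on null curves, with multiplicity at most one at every point. The pair $(F_0,Z)$ is then canonical, that is, $K_F+\sigma_*^{-1}Z\ge\sigma^*Q$. Together with the Hodge index theorem this gives
$$H\cdot K_F\ge H_0\cdot Q>0,\qquad (H_0\cdot Q)^2\ge H^2\,Q^2 .$$
Since $H^2\le2/3$, inequality \eqref{goal} follows if some admissible $Q$ satisfies one of
\begin{equation}\label{three}
Q^2\ge\tfrac32,\qquad H_0\cdot Q\ge1,\qquad H_0\cdot Q\le\tfrac23Q^2 .
\end{equation}

Taking $Q=K_0$, we may assume that $K_0^2=1$ and $0<H_0\cdot K_0<1$. Then $H_0\cdot K_0$ is not an integer, so some null curve $\Gamma$ has $\kappa=K_0\cdot\Gamma\ge1$.

If $\Gamma$ is singular, with largest multiplicity $e$, then $\Gamma^2\ge e(e-1)-2-\kappa$. Hence
$$(K_0+\Gamma/e)^2\ge1+\frac{e^2+e-3}{e^2}>\frac32 .$$
If $\Gamma$ is smooth, then $(K_0+\Gamma/2)^2=\frac12+\frac34\kappa+\frac12p_a(\Gamma)$. This exceeds $\frac32$ unless $\Gamma$ is a rational $(-3)$-curve. Two distinct null $(-3)$-curves give $(K_0+(\Gamma+\Gamma')/3)^2\ge\frac53$. So we may assume that exactly one null curve $\Gamma_1$ is a $(-3)$-curve, and that all the others are $(-2)$-curves.

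Take a maximal chain of null curves $\Gamma_1,\dots,\Gamma_n$, with $n\ge1$, in which $\Gamma_i\cdot\Gamma_{i+1}=1$ and non-consecutive curves are disjoint. Suppose first that another null curve $\Gamma'$ meets the chain. Let $i$ be the least index with $\Gamma'\cdot\Gamma_i>0$. Put $G=\Gamma'+\Gamma_{i+1}$ if $i<n$, and $G=\Gamma'$ if $i=n$. Then $G^2\ge-4$ and $G\cdot\Gamma_i\ge2$, by maximality when $i=n$. Also $G$ misses $\Gamma_1,\dots,\Gamma_{i-1}$. Therefore
$$Q=K_0+\tfrac12(\Gamma_1+\dots+\Gamma_i)+\tfrac14G$$
is admissible, and $Q^2\ge2-\frac34+\frac12-\frac14=\frac32$.

If no other null curve meets the chain, take the admissible divisor
$$Q=K_0+\sum_{i=1}^n\frac{n+1-i}{2n+1}\,\Gamma_i .$$
It is orthogonal to every null curve, and $Q^2=\frac{3n+1}{2n+1}$. In particular $H_0\cdot Q=\down{H_0}\cdot Q\in\frac1{2n+1}\mathbb Z$. So either $H_0\cdot Q\ge1$, or $H_0\cdot Q\le\frac{2n}{2n+1}<\frac23Q^2$. In every case one of the conditions \eqref{three} holds.
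\end{proof}

\begin{claim}\label{g}
We have $g(1)^2>49/6$ and $g(2)>2$.
\end{claim}
\begin{proof}
By Claim \ref{twothirds}, $g(0)>8/\sqrt6$. If $g(1)\le7/\sqrt6$, apply Lemma \ref{line} with $(t_0,a,b)=(0,1,7/\sqrt6)$. Then $2<\theta<8$, and
$$m^3V\le\frac{49}6\cdot\frac{\theta^3}{(\theta-1)^2}\le\frac{49}6\cdot\frac{8^3}{7^2}=\frac{256}3,$$
contrary to \eqref{mean}.

In particular $g(1)>5/2$. If $g(2)\le2$, apply Lemma \ref{line} with $(t_0,a,b)=(1,2,2)$. Then $2<\theta<6$. If $\theta\ge7/2$, we get $m^3V\le4\theta^3/(\theta-2)^2<77$. If $\theta<7/2$, we use that $\int_0^2(t-1)g^2dt\le0$ by monotonicity, and get
$$\frac{m^3V}{10}<12\int_2^\theta(t-1)\frac{(\theta-t)^2}{(\theta-2)^2}\,dt=\theta^2-4<\frac{33}4 .$$
Both conclusions contradict $m^3V>256/3$.
\end{proof}

Since $g(2)>2$, Lemmas \ref{nonv} and \ref{lift} show that $|(m+1)K|$ separates general points on different fibres. It remains to show that it is birational on $F$. Suppose that it is not.

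Fix an approximation $M$ of type $(m,1)$ with $M^2>8$, on a model $Y$ of $F$. There are two distinct points $x,y\in Y$ that $|(m+1)K|$ does not separate. Although the pair may be special, each of the two points can be taken very general, also with respect to all approximations and their models. By Lemma \ref{lift}, no adjoint system of an approximation of type $(m,1)$ separates them.

\begin{claim}\label{reider}
There is an irreducible curve $C\subset Y$ through $x$ and $y$ with $\vol(M-C)>2$. Moreover, $P(M'-C)\cdot C\le2$ for every approximation $M'$ of type $(m,1)$ with $M'-C$ big.
\end{claim}

Here and below, $C$ also denotes its strict transforms on other models. They are nef, since they contain $x$.

\begin{proof}
Let $\nu:\widetilde Y\to Y$ be the blow-up of $x$ and $y$. Since $M^2>8$, the divisor $\nu^*M-2E_x-2E_y$ is big. Let $P+N$ be its Zariski decomposition.

We first show that $P\cdot E_x$ and $P\cdot E_y$ are positive. The function
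$$v(s,t)=\vol(\nu^*M-sE_x-tE_y)^{1/2}$$
is $C^1$ and concave near $[0,2]^2$, and non-increasing in each variable. Suppose that $P\cdot E_y=0$. Then $\partial_tv(2,2)=0$, so $v(2,2)=v(2,0)$. Both points are very general, so $v(2,0)=v(0,2)$. Hence $v(s,2)$ is constant for $0\le s\le2$, and $\partial_sv(2,2)=0$ as well. By concavity $v$ has its maximum at $(2,2)$. This is impossible, because $v(s,0)^2=M^2-s^2$ for small $s>0$. The argument for $E_x$ is the same.

It follows that $N$ is the strict transform of $\overline N=\nu_*N$. Also $\mult_x\overline N=2-P\cdot E_x<2$, and likewise at $y$. We can write
$$K_{\widetilde Y}+\up P=\nu^*(K_Y+\up M)-E_x-E_y-J,$$
where $J=\up{\nu^*M}-\up{\nu^*M-N}$ is effective and equals $\down N$ near $E_x\cup E_y$. Suppose that $\down{\overline N}$ misses $x$. Then $E_x$ is a connected component of $E_x+E_y+J$, and the vanishing of $H^1(K_{\widetilde Y}+\up P)$ separates $x$ from $y$. The same applies to $y$. Thus $\down{\overline N}$ has multiplicity exactly one at each point. Let $C\ni x$ and $C'\ni y$ be its components there.

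Suppose that $C\ne C'$. The curves are nef, and their strict transforms on $\widetilde Y$ have squares $C^2-1$ and $C'^2-1$. Since the support of $N$ is negative definite, $C^2=C'^2=C\cdot C'=0$. So $C$ and $C'$ are smooth fibres of one of the countably many fibrations of $Y$. The divisor $M-C-C'\ge\nu_*P$ is big. Let $N_0$ be its negative part, and put $G=\up{M-N_0}$. By Lemma \ref{curve}, $H^0(K_Y+G)$ surjects onto
$$H^0(K_C+G|_C)\oplus H^0(K_{C'}+G|_{C'}),$$
and the first summand is non-zero. Only countably many divisors $G$ can occur, because $N_0$ is supported on negative curves. For each fibration and each such $G$, the base points of the systems on the general fibres lie in a proper closed subset of $Y$. The very general point $x$ avoids all these subsets. Hence $x$ and $y$ are separated, a contradiction.

Therefore $C=C'$, and $M-C\ge\nu_*P$ is big. The second assertion of the claim follows from Lemma \ref{curve}, since a very ample system on $C$ would separate $x$ and $y$.

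Finally, let $M-C=P'+N'$ be the Zariski decomposition. As $\nu_*P$ is nef, $N'\le\overline N-C$. Moreover $N'$ avoids $x$ and $y$. The strict transform of $C+N'$ is supported on $N$, so $(C+N')^2-2<0$. Hence
$$8<M^2=P'^2+2P'\cdot C+(C+N')^2<\vol(M-C)+6 . \qedhere$$
\end{proof}

For rational $t,u\ge0$ define
$$h(t,u)=\sup P(M'-uC)\cdot C,$$
where $M'$ runs over the approximations of type $(m,t)$ with $M'-uC$ big, provided that there are any. By \eqref{der}, these numbers do not depend on the model on which they are computed. The function $h$ is positive, and it is concave by the superadditivity of approximations and of positive parts. Put $\xi=H\cdot C>0$, so that $h(0,0)=m\xi$.

\begin{claim}\label{drop}
We have $h(1,1)\le\min\{2,\ m\xi-2\}$.
\end{claim}
\begin{proof}
The bound $2$ is Claim \ref{reider}, and it implies the other bound if $\xi\ge1$. Suppose that $\xi<1$, and choose an integer $n\gg m$ with $n\xi\in\mathbb Z$. Let $M'$ have type $(m,1)$, with $M'-C$ big. There is an approximation $M''\ge M'+(n-m)H$ of type $(n,1)$, and
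$$e:=P(M''-C)\cdot C\ge P(M'-C)\cdot C+(n-m)\xi>2 .$$
By Lemmas \ref{lift} and \ref{curve}, the restriction of $|(n+1)K|$ to $C$ contains, up to a fixed part, a very ample system of degree at least $2p_a(C)-2+e\ge2+e$. By \eqref{floor}, $2+e\le\down{(n+1)\xi}=n\xi$. Thus $P(M'-C)\cdot C\le m\xi-2$.
\end{proof}

The domain of $h$ contains $(0,0)$, $(2,0)$ and $(1,u)$ for some $u>1$. So $h$ has a supporting plane at $(1,1)$, say with slopes $-\alpha$ and $-\beta$. Evaluating it at $(0,0)$ and using Claim \ref{drop}, we get
$$\alpha+\beta\ge2,\qquad h(t,u)\le\ell(t,u):=2-\alpha(t-1)-\beta(u-1).$$
In particular $0<\ell(2,0)=2-\alpha+\beta\le2\beta$, so $\beta>0$. Integrating \eqref{der} gives
\begin{equation}\label{slice}
\vol(M'-uC)\le\frac{\ell(t,u)^2}{\beta}
\end{equation}
for every approximation $M'$ of type $(m,t)$. Hence $g(t)^2\le\ell(t,0)^2/\beta$.

We apply \eqref{slice} at three points, using Claims \ref{g} and \ref{reider}.
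\begin{itemize}
\item At $(2,0)$ it gives $4<\ell(2,0)^2/\beta\le4\beta$. So $\beta>1$ and $\ell(2,0)>2$, that is, $\alpha<\beta$.
\item At $(1,1)$ it gives $2<4/\beta$, so $\beta<2$.
\item At $(1,0)$ it gives $49/6<(2+\beta)^2/\beta$, that is, $(2\beta-3)(3\beta-8)>0$. So $\beta<3/2$.
\end{itemize}
Thus $1<\beta<3/2$ and $2-\beta\le\alpha<\beta$. In this range $(2+\alpha+\beta)^3/\alpha$ is a decreasing function of $\alpha$. Since $\ell(t,0)\ge0$ for $t<\tau$, we obtain
$$m^3V=3\int_0^\tau g^2\,dt\le\frac{(2+\alpha+\beta)^3}{\alpha\beta}\le\frac{64}{\beta(2-\beta)}<\frac{256}{3}.$$
This contradicts \eqref{mean} and completes the proof of Theorem \ref{bir}. \qed

\medskip
We finish by checking that the constant is optimal. Weighted hypersurfaces are the usual source of such examples (compare \cite{cd}, Example 5.3), and we claim no novelty for this one.

\begin{exa}\label{ex}
Let $X\subset\mathbb P(1,1,3,4,11)$ be given by $z^2=f_{22}(t_0,t_1,x,y)$, with $f_{22}$ general. By Bertini's theorem, $X$ is smooth away from the coordinate points of $x$ and $y$.

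At the first point, the monomial $x^6y$ shows that $X$ has a terminal singularity of type $\frac13(1,1,2)$. At the second, the terms $z^2$, $x^2y^4$ and $q_2(t_0,t_1)y^5$ show that $X$ is the quotient of an ordinary double point by $\mu_4$, acting with weights $(1,1,3,3)$. Blow up the double point. The exceptional quadric has discrepancy one, and $-1\in\mu_4$ acts as a reflection in it. So the quotient of the blow-up by $\mu_4$ is crepant over $X$. Its singularities along the exceptional divisor are four points of type $\frac12(1,1,1)$.

Hence $X$ has canonical singularities. We have $K_X=\OO_X(2)$, and
$$\vol(X)=\frac{2^3\cdot22}{3\cdot4\cdot11}=\frac43 .$$
The sections of $5K_X=\OO_X(10)$ do not involve $z$. So $\phi_5$ factors through the double cover $X\to\mathbb P(1,1,3,4)$, and it is not birational.
\end{exa}

\end{document}
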